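\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Qur}{\Q_p^{\mathrm{ur}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
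\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Neg}{neg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title[Crystalline obstruction to atypical hypersurfaces]{Crystalline obstruction and the unramified Zilber--Pink problem for hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider smooth hypersurfaces over $\Qbar$ with good reduction at one unramified place above a prime $p$, of degree large compared with $p$.
In dimension at least three, we prove that only finitely many of them outside a fixed proper closed subset of the moduli space carry unexpected algebraic cycles.
In dimension two, we prove that those of Picard number at least three are not Zariski dense.
Bounded ramification and abelian extensions are also allowed, and neither the height nor the degree of the field of definition is bounded.
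These are cases of the Zilber--Pink conjecture of Baldi--Klingler--Ullmo that include isolated points of the Hodge locus.
The full conjecture remains open.
\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge 2$ and $d\ge n+3$. Let $M$ be the moduli space over $\Q$ of smooth hypersurfaces of degree $d$ in $\PP^{n+1}$, and let $m=\binom{n+d+1}{d}-(n+2)^2$ be its dimension.
The hypersurfaces $X$ with unexpected algebraic cycles, on $X$ or on a power of $X$, form a countable union of subvarieties of $M$.
The Zilber--Pink conjecture of Baldi, Klingler and Ullmo \cite[Conjectures 2.5 and 3.5]{BKU} predicts that this union is not Zariski dense if $n\ge3$. For $n=2$ it predicts the same for the components of unexpected dimension.
They prove this for the components of positive dimension. The problem is to control the isolated points.

Our main results, Theorems~\ref{thm:main} and~\ref{thm:allp}, do so under a condition at a single $p$-adic place. We need two definitions to state them.

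Let $V_X$ be the primitive de~Rham cohomology of $X$ in degree $n$, and let $\fg_X$ be the Lie algebra of the orthogonal or symplectic group of $V_X$.
Let $\fh_X\subset\fg_X$ be the annihilator of the motivated classes, in the sense of Andr\'e, in all tensor powers of $V_X$. These include the classes of algebraic cycles on powers of $X$.
With $F$ the Hodge filtration, put
\[
  \kappa(X)=\dim \fg_X/(\fh_X+F^0\fg_X).
\]
This is the number of conditions that these classes impose on the periods of $X$. We call $X$ \emph{atypical} if $\kappa(X)>m$.
Such an $X$ lies in the atypical Hodge locus of \cite{BKU}. Under the Hodge conjecture, $\fh_X$ is the Lie algebra of the Hodge group.

Fix a prime $p$ and an embedding $\Qbar\subset\Qbar_p$. A \emph{Lie extension} is a Galois extension $L$ of $\Qur$ whose group is a $p$-adic Lie group, possibly finite.
For $e\ge1$, let $\Sigma(L,e)$ be the set of $X\in M(\Qbar)$ that have a model as a smooth hypersurface over the integers of $\Qbar_p$, and whose field of moduli $\Q_p(X)$ satisfies $[L\cdot\Q_p(X):L]\le e$.
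Finally, for $n\ge3$ we construct in Section~\ref{sec:monodromy} a proper closed subset $Z\subset M$, defined over $\Q$, that depends only on $n$ and $d$.

\begin{theorem}\label{thm:main}
For each $n\ge2$ there is an integer $d_1(n)$ such that the following holds for every prime $p$, every $d\ge\max\bigl(d_1(n),p^{10^9}\bigr)$, every Lie extension $L$ and every $e$.
\begin{enumerate}
\item If $n\ge3$, then only finitely many $X\in\Sigma(L,e)\setminus Z$ have $\fh_X\ne\fg_X$. In particular, if $n$ is even, only finitely many have a nonzero primitive algebraic class.
\item If $n=2$, then the atypical surfaces in $\Sigma(L,e)$ are not Zariski dense in $M$. They include all surfaces in $\Sigma(L,e)$ of geometric Picard number at least three.
\end{enumerate}
\end{theorem}

We have made no attempt to optimize the exponent. Without any relation between $d$ and $p$ we obtain the following.

\begin{theorem}\label{thm:allp}
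Let $n\ge2$ and $d\ge n+3$, and let $p$ be any prime. For every Lie extension $L$ and every $e$ there is an integer $f$ such that the atypical $X\in\Sigma(L,e)$ with $[\Q_p(X):\Q_p]>f$ are not Zariski dense in $M$. If $n\ge3$, only finitely many of them lie outside $Z$.
\end{theorem}

The conclusions are invariant under $\Gal(\Qbar/\Q)$. Taking $L=\Qur$, Theorem~\ref{thm:main} therefore applies at once to all hypersurfaces, over all number fields, that have good reduction at \emph{some} place above $p$ of ramification index at most $e$.
It also applies to all hypersurfaces over the maximal abelian extension of a given number field that have good reduction at some place above $p$.
These sets are Zariski dense. They contain a positive proportion of the hypersurfaces over $\Q$ (Example~\ref{ex:density}).

\subsection{Obstructing all conjugates of a cycle}

We first explain the idea for a single cycle. Suppose $n=2r$, let $X$ be a smooth hypersurface over the Witt vectors of $\overline\F_p$, and let $\sigma$ be the Frobenius automorphism of the base.
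Put $b=\dim V_X$, and let $c$ be the codimension of $F^r$ in $V_X$.

A primitive algebraic class $\xi$ lies in $F^rV_X$, and its conjugate $\sigma^i\xi$ lies in $F^rV_{\sigma^iX}$.
Crystalline Frobenius identifies $V_{\sigma^iX}$ with $V_X$ and sends $\sigma^i\xi$ to a multiple of $\xi$. We thus get $k+1$ subspaces of codimension $c$ in $V_X$, one for each of $X,\sigma X,\dots,\sigma^kX$, and they contain a common nonzero vector.
This is a condition of codimension at least $(k+1)c-b+1$, and it no longer mentions $\xi$.

The tuple $(X,\sigma X,\dots,\sigma^kX)$ has $(k+1)m$ moduli. If $c>m$ and $k$ is large, there are more conditions than moduli.
Moreover all such tuples lie in a single affinoid, whatever the reduction of $X$, so the condition has only finitely many irreducible components.
By the Ax--Schanuel theorem each component lies in a subvariety with small monodromy. By the generic Torelli theorem, either $X$ then lies in a proper closed subset, or two of its conjugates are isomorphic.

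\subsection{Small residue fields}

In the last case the reduction of $X$ is defined over a field with at most $p^k$ elements. Its linear Frobenius preserves the algebraic classes, and we need to know that its eigenspaces are small.
A hypersurface of large degree over a small field has few points compared with $b$, and this forces the eigenvalues to spread out.
This is the only use of the inequality between $d$ and $p$. For it to work, $k$ must be bounded independently of $d$. We prove this in Proposition~\ref{prop:gap}.

\subsection{What is not proved}

We do not prove the full conjecture. Our argument says nothing about hypersurfaces with bad reduction at all small primes, or about fields with arbitrary ramification.
It treats motivated classes, because a Hodge class is not known to remain Hodge under Galois conjugation. For Picard numbers of surfaces this is no restriction.
Example~\ref{ex:hermitian} shows that the method needs some inequality between $d$ and $p$.

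\subsection{Previous approaches}

The specialization theorem of Andr\'e \cite{An96} places the rational points with extra motivated classes in a thin set. Maulik and Poonen \cite{MP} show that the locus where the Picard number jumps is $p$-adically nowhere dense.
Baldi, Binyamini and Urbanik \cite{BBU} show that Hodge generic algebraic points are dense.
None of these statements prevents the special points from being Zariski dense. Indeed, surfaces of Picard number at least two are dense \cite{CHM}.

Over a curve, Cadoret and Tamagawa \cite{CT} prove finiteness for points of bounded degree. In higher dimension the sparsity of such points is conjectured by Cadoret \cite{Ca}; see \cite{CaSt} for points with toric Galois image.
The Zilber--Pink conjecture for mixed Shimura varieties has recently been announced \cite{OAI}. The period domains considered here are not Hermitian symmetric.
As far as we know, Theorem~\ref{thm:main} gives the first non-density statement for isolated atypical hypersurfaces under a condition at only one place.

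Several of our tools come from earlier work.
Costa and Sert\"oz \cite[\S2.4]{CoSe} bound the middle Picard number of a given hypersurface by requiring all Frobenius translates of a class to lie in the Hodge filtration. We use this obstruction, in families and for arbitrary tensors.
Lawrence and Venkatesh \cite{LV} combine $p$-adic period maps, Frobenius centralizers and the theorem of Bakker and Tsimerman to study points with good reduction outside a finite set of primes. Lemma~\ref{lem:AS} adapts their transfer from $\C$ to $\C_p$.
The affinoid of tuples of Frobenius conjugates is a version of Buium's jet space \cite{Bu}. Jet spaces are applied to the Zilber--Pink conjecture by Dogra \cite{Do}, and to its unramified case for abelian varieties by Dogra and Saha \cite{DS}.
The use of nearby conjugates of a ramified point goes back to Boxall \cite{Bo}. The spreading of eigenvalues is the mechanism of \cite{Se97}.

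\subsection{Overview}

In Section~\ref{sec:transport} we show that crystalline cohomology identifies the Lie algebras $\fh_X$ of Galois conjugate hypersurfaces.
In Section~\ref{sec:count} we count the conditions that this imposes on Hodge filtrations.
In Section~\ref{sec:algebraic} we pass from these $p$-adic analytic conditions to algebraic ones.
The two theorems are proved in Section~\ref{sec:proof}, and Section~\ref{sec:examples} contains examples.

\section{Transporting cycles between Galois conjugates}\label{sec:transport}

We fix a chart for the moduli space, record what we need about $\fh_X$, and then compare $X$ with its conjugates.
Throughout, $\cO$ is the ring of integers of $\Qbar_p$. Cohomology groups are tensored with $\C_p$, and we fix a field isomorphism $\iota\colon\C_p\simeq\C$.

\subsection{The moduli space}\label{sec:moduli}

The stack $\cM$ of smooth hypersurfaces of degree $d$ in $\PP^{n+1}$ is a smooth separated Deligne--Mumford stack of finite type over $\Z$ \cite{Ben}.
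Choose an \'etale surjection $S\to\cM$ with $S$ a closed subscheme of $\mathbb{A}^N_\Z$, and write $X_s$ for the hypersurface at $s$.
The scheme $R=S\times_\cM S$ of isomorphisms is finite over $S\times S$ and \'etale over each factor.
There is an integer $\mu$ such that a given hypersurface over $\Qbar_p$ is isomorphic to $X_s$ for at most $\mu$ points $s\in S(\Qbar_p)$.

Since $\cO$ is strictly henselian, every $X\in\Sigma(L,e)$ is isomorphic to $X_s$ for some $s\in S(\cO)$. Such a point is algebraic over $\Q$ and satisfies $[L(s):L]\le\mu e$.
We abbreviate $V_{X_s}$ to $V_s$, and similarly for $\fh$. For points of $\mathbb{A}^N$ we use the maximum norm, and powers are taken coordinatewise.

We need three classical facts over $\C$.
\begin{itemize}
\item On each component of $S_\C$, the connected algebraic monodromy group is the group $G=\mathrm{SO}(V)$ for $n$ even and $G=\mathrm{Sp}(V)$ for $n$ odd \cite{Be}. As $b=\dim V\ge52$, its Lie algebra $\fg$ is simple.
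\item The period map is an immersion on $S_\C$, by the infinitesimal Torelli theorem of Griffiths.
\item If $X$ is very general and $H^n(X',\Q)_{\mathrm{prim}}\simeq H^n(X,\Q)_{\mathrm{prim}}$ as Hodge structures, for $X'\in M(\C)$, then $X'\simeq X$. This is Donagi's theorem \cite{Don} in the form \cite[Theorem 0.2]{Vo}. Its exceptional cases do not occur for $d\ge n+3$.
\end{itemize}

\subsection{The motivic Lie algebra}

Let $h^0,\dots,h^n$ be the primitive Hodge numbers, which are all positive.
A \emph{grading element} is a semisimple $y\in\fg$ that has the eigenvalue $2i-n$ on $V$ with multiplicity $h^i$.
It defines a filtration $F_y$, where $F_y^i$ is the sum of the eigenspaces with eigenvalue at least $2i-n$.
The grading elements form a single $G$-orbit $\cY$, and their filtrations form the flag variety $\cF$, which is the compact dual of the period domain.
The tangent space of $\cF$ at $F$ is $\fg/F^0\fg$.

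A subalgebra $\fk\subset\fg$ \emph{splits} $F$ if $F=F_y$ for some $y\in\fk\cap\cY$. We put
\[
  \kappa(\fk,F)=\dim\fg/(\fk+F^0\fg),\qquad \nu(\fk)=\dim\fg/\fk .
\]
If $y\in\fk$, then $\kappa(\fk,F_y)$ is the number of negative eigenvalues of $\ad y$ on $\fg/\fk$.

Motivated classes are compatible with isomorphisms, with Galois conjugation and with extensions of algebraically closed fields, and motivic Galois groups are reductive \cite{An96}.
Hence $\fh_X$ is the Lie algebra of a reductive subgroup of $G$, and $\kappa(X)$ is Galois invariant.
Motivated classes are Hodge classes on $X^\iota$, so they are killed by the grading element of the Hodge decomposition. Therefore \emph{$\fh_X$ splits the Hodge filtration of $X$}.

Tori in $G$ fall into infinitely many conjugacy classes, so it is convenient to enlarge $\fh_X$.
Let $\fh$ be the Lie algebra of a reductive subgroup. Let $\fl$ be the centralizer in $\fg$ of the centre of $\fh$, let $\fz(\fl)$ be the centre of $\fl$, and put $\fh^+=\fh+\fz(\fl)$.
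Let $\cK$ be the set of all subalgebras of the form $\fh^+$. It is stable under similitudes of $V$. We write $\fk_X=\fh_X^+$.

\begin{lemma}\label{lem:envelope}
The set $\cK$ is a finite union of $G$-conjugacy classes. If $\fh$ splits $F$, then $\kappa(\fh^+,F)=\kappa(\fh,F)$.
\end{lemma}
\begin{proof}
The algebra $\fl$ is a Levi subalgebra containing $\fh$, and $\fh^+=[\fh,\fh]\oplus\fz(\fl)$.
There are finitely many classes of Levi subalgebras, and each contains finitely many classes of semisimple subalgebras \cite{Ri}.
If $y\in\fh$, then $\fz(\fl)$ commutes with $y$ and so lies in $F_y^0\fg$.
\end{proof}

\subsection{Crystalline transport}\label{sec:crys}

For $s\in S(\cO)$ let $\bar s\in S(\overline\F_p)$ be its reduction. Berthelot and Ogus \cite{BO} identify $V_s$ with the primitive crystalline cohomology of $X_{\bar s}$, tensored with $\C_p$. This identification is functorial in $X_s$ and respects cup products.

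Let $\Fr$ be the Frobenius of $S_{\F_p}$, and suppose that $\bar s'=\Fr^j(\bar s)$ with $j\ge0$. Pulling back along the relative Frobenius $X_{\bar s}\to X_{\bar s'}$ gives a linear similitude
\[
  \Psi^j_{s,s'}\colon V_{s'}\longrightarrow V_s .
\]
The Gauss--Manin connection underlies a convergent $F$-isocrystal \cite[\S3]{Og}. Consequently, for each rational $\delta>0$, the maps $\Psi^j_{s,s'}$ are the fibres of a horizontal isomorphism $\pr_2^*V\to\pr_1^*V$ of analytic vector bundles on the affinoid
\begin{equation}\label{eq:tube}
  \bigl\{(s,s')\in S(\cO_{\C_p})^2 : |s'-s^{p^j}|\le p^{-\delta}\bigr\}.
\end{equation}

We say that $\tau\in\Gal(\Qbar_p/\Q_p)$ has \emph{degree} $j$ if it induces $x\mapsto x^{p^j}$ on $\overline\F_p$.

\begin{lemma}\label{lem:transport}
Let $s\in S(\cO)$, and let $\tau$ have degree $j\ge0$. Then $\Psi^j_{s,\tau s}$ conjugates $\fh_{\tau s}$ to $\fh_s$, and $\fk_{\tau s}$ to $\fk_s$.
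\end{lemma}
\begin{proof}
We follow the argument of Blasius \cite{Bl}. Let $\xi\in V_s^{\otimes r}$ be a motivated class of codimension $i$.
It is obtained from algebraic classes by cup product, the Lefschetz involution and push-forward. These data are defined over a finite extension $K$ of $\Q_p$, so the \'etale realization of $\xi$ is $\Gal(\Qbar_p/K)$-invariant.

The $p$-adic de~Rham comparison isomorphism respects cycle classes, cup products and Poincar\'e duality \cite[Appendix]{Ts}. It therefore matches the two realizations of $\xi$.
Since $X_s^r$ has good reduction, the crystalline comparison theorem shows that $\xi$ lies in $H^{2i}_{\mathrm{crys}}(X_{\bar s}^r/W(\overline\F_p))[1/p]$ and that $\phi\xi=p^i\xi$, where $\phi$ is the semilinear Frobenius.

Base change gives a $\tau$-semilinear bijection $\tau_*\colon V_s\to V_{\tau s}$, which is a bijection on motivated classes. By construction $\Psi^j_{s,\tau s}\circ\tau_*=\phi^j\otimes\tau$.
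Hence $\Psi^j_{s,\tau s}$ sends $\tau_*\xi$ to $p^{ij}\xi$. It thus identifies the annihilators of the motivated classes, and with them their enlargements.
\end{proof}

\section{Counting conditions on the Hodge filtration}\label{sec:count}

We now bound the size of the sets of filtrations that will occur. Section~\ref{sec:split} is valid in every degree. The other two subsections supply the estimates needed for Theorem~\ref{thm:main}.

\subsection{Filtrations split by a subalgebra}\label{sec:split}

\begin{lemma}\label{lem:orbit}
Let $\fk\subset\fg$ be a subalgebra and $\kappa_0$ an integer. The filtrations $F$ split by $\fk$ with $\kappa(\fk,F)\ge\kappa_0$ form a constructible subset of $\cF$ of codimension at least $\kappa_0$.
\end{lemma}
\begin{proof}
Let $\cY'$ be an irreducible component of $\fk\cap\cY$. The eigenvalues of $\ad y$ are integers, so $\kappa(\fk,F_y)$ is constant on $\cY'$.
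The tangent space of $\cY'$ at $y$ lies in $\fk\cap[\fg,y]$. This equals $[\fk,y]$, because $\ad y$ is semisimple and preserves $\fk$.
The differential of $\cY\to\cF$ sends $[x,y]$ to the class of $x$ in $\fg/F_y^0\fg$. Its rank on $\cY'$ is therefore at most $\dim\cF-\kappa(\fk,F_y)$, and the same bound holds for the dimension of the image of $\cY'$.
\end{proof}

\begin{definition}
For $k\ge1$, let $\Theta_k\subset\cF^{k+1}$ be the Zariski closure of the set of $(F_0,\dots,F_k)$ for which some $\fk\in\cK$ splits every $F_i$ and satisfies
\[
  (k+1)\bigl(\kappa(\fk,F_i)-m\bigr)>\nu(\fk)\qquad\text{for all } i.
\]
For a semisimple similitude $\varphi$ of $V$, let $\Theta_\varphi\subset\cF$ be the Zariski closure of the set of $F$ that are split by some $\fk\in\cK$ normalized by $\varphi$ with
\[
  \kappa(\fk,F)-m>\dim(\fg/\fk)^\varphi .
\]
\end{definition}

\begin{proposition}\label{prop:codim}
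The set $\Theta_k$ is invariant under the diagonal action of similitudes, and has codimension greater than $(k+1)m$. The set $\Theta_\varphi$ has codimension greater than $m$.
\end{proposition}
\begin{proof}
The invariance is clear. By Lemma~\ref{lem:envelope} we may consider one conjugacy class $\mathcal{C}\subset\cK$ at a time. Let $\nu$ be the value of $\nu(\fk)$ on $\mathcal{C}$, so that $\dim\mathcal{C}\le\nu$.

Let $\kappa_0$ be the least integer with $(k+1)(\kappa_0-m)>\nu$. By Lemma~\ref{lem:orbit}, the contribution of $\mathcal{C}$ to $\Theta_k$ has codimension at least $(k+1)\kappa_0-\nu>(k+1)m$.

Let $\mathcal{C}'$ be an irreducible component of the set of points of $\mathcal{C}$ fixed by $\varphi$. The tangent space of $\mathcal{C}$ at $\fk\in\mathcal{C}'$ is a quotient of $\fg/\fk$, and $\varphi$ is semisimple. So $\dim\mathcal{C}'\le\dim(\fg/\fk)^\varphi$.
The filtrations contributed by $\fk$ to $\Theta_\varphi$ therefore satisfy $\kappa(\fk,F)>m+\dim\mathcal{C}'$. Now apply Lemma~\ref{lem:orbit} and let $\fk$ vary in $\mathcal{C}'$.
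\end{proof}

\subsection{Subalgebras in large degree}

Put $h=\max_i h^i$. For fixed $n$ and $d\to\infty$ we have
\begin{equation}\label{eq:asymp}
  b\sim d^{n+1},\qquad \frac mb\to\frac1{(n+1)!},\qquad \limsup\frac hb\le\frac23 .
\end{equation}
Indeed, by Griffiths' description of the Jacobian ring, $h^i$ is the number of integer points of $[1,d-1]^{n+2}$ with coordinate sum $(i+1)d$.
Hence $h^i/d^{n+1}$ tends to a value of the density of a sum of $n+2$ independent uniform variables on $[0,1]$. For four variables the maximum of this density is $2/3$, and further convolution does not increase it.

For a nondegenerate subspace $V'\subset V$, let $\fg(V')\subset\fg$ be the Lie algebra of its isometry group.

\begin{definition}
A hypersurface $X$ is \emph{exceptional} if $n\ge3$ and $\fh_X\ne\fg$, or if $n=2$ and $\fh_X$ contains $\fg(V')$ for no nondegenerate $V'$ of codimension at most one.
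\end{definition}

Every atypical $X$ is exceptional. This is clear for $n\ge3$.
If $n=2$ and $X$ is not exceptional, then $\fh_X$ equals $\fg$ or $\fg(V')$ for a hyperplane $V'$, because $\fg/\fg(V')\simeq V'$ is irreducible. In both cases $\kappa(X)\le h^{2}=\binom{d-1}{3}\le m$.
Also, such an $\fh_X$ kills at most a line in $V$. So every surface of Picard number at least three is exceptional.

\begin{proposition}\label{prop:gap}
There is an integer $d_1(n)$ such that for $d\ge d_1(n)$ and every exceptional $X$, there is an integer $w\ge1$ with the following properties.
\begin{enumerate}
\item $\kappa(X)-m\ge10^{-4}wb$. In particular $X$ is atypical.
\item $\nu(\fk_X)\le wb$.
\item If $\varphi$ is a semisimple similitude that normalizes $\fh_X$, and its eigenspaces in $V$ have dimension at most $t$, then $\dim(\fg/\fk_X)^\varphi\le2wt$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $\fh=\fh_X$ and $\kappa=\kappa(X)$, and let $y\in\fh$ be a grading element for the Hodge filtration.
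For a space $E$ on which $y$ acts, let $\Neg(E)$ be the number of negative eigenvalues. Thus $\kappa=\Neg(\fg/\fh)$.
By \eqref{eq:asymp} we may assume that $b$ is large, $m\le b$ and $h\le0.7b$.
The eigenvalues of $y$ on any nondegenerate $y$-stable subspace are symmetric about zero. In particular $\Neg(V)\ge0.15b$.

The $\fh$-module $V$ is semisimple. It is therefore an orthogonal sum of nondegenerate submodules, each of which is irreducible or of the form $U\oplus U^*$ with $U$ and $U^*$ irreducible and isotropic.
We distinguish four cases. In the first three we show that $\kappa\ge3\cdot10^{-4}b^2$. We can then take $w=b$, since $\dim\fg\le b^2$ and $\dim\End(V)^\varphi\le tb$.

\emph{Case 1: every summand has dimension at most $0.99b$.}
Group the summands to write $V=V'\oplus V''$ with both dimensions at least $0.01b$. One of the two spaces, say $V'$, has $\Neg(V')\ge0.075b$. At least $0.005b$ eigenvalues on $V''$ are non-positive.
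Since $\fg/\fh$ surjects onto $V'\otimes V''$, we get $\kappa\ge0.075\cdot0.005\,b^2$.

In the other cases there is a summand $V'$ of dimension $b'>0.99b$. Let $V''$ be its orthogonal complement and put $a=b-b'$. Let $\fh'$ be the image of $\fh$ in $\fg(V')$, so that $\fh\subset\fh'\oplus\fg(V'')$.

\emph{Case 2: $V'=U\oplus U^*$.}
We have $\Neg(V')\ge0.14b$, so we may assume $\Neg(U)\ge0.07b$. Here $\fh'\subset\mathfrak{gl}(U)$, and $\fg(V')/\mathfrak{gl}(U)$ contains $\bigwedge^2U$ or $\mathrm{Sym}^2U$. Hence $\kappa\ge0.002b^2$.

\emph{Case 3: $V'$ is irreducible and $\fh'\ne\fg(V')$.}
Then $\fh'$ is semisimple, and we claim that $\dim\fh'\le b^2/8+O(b)$.
If $\fh'$ is not simple, then $V'$ is a tensor product of self-dual representations of dimensions $u,u'\ge2$, and
\[
  \dim\fh'\le\tbinom{u+1}{2}+\tbinom{u'+1}{2}\le b^2/8+b/4+3 .
\]
If $\fh'$ is simple and $\dim\fh'>248$, then it is classical of rank at least nine. The representation $V'$ is not the standard one or its dual, since it is self-dual and $\fh'\ne\fg(V')$.
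Every other nontrivial irreducible representation of such an algebra has dimension at least $\frac13\dim\fh'$, by Weyl's formula. This proves the claim.

The eigenvalues of $\ad y$ on $\fh'$ and on $\fg(V')$ are symmetric. The zero eigenspace in $\fg(V')$ has dimension at most $hb'/2+O(b)$. Therefore
\[
  \kappa\ge\Neg\fg(V')-\Neg\fh'\ge\frac{b'(b'-h)}{4}-\frac{b^2}{16}-O(b)\ge0.009b^2 .
\]

\emph{Case 4: $\fh'=\fg(V')$.}
The kernel of $\fh\to\fg(V'')$ is an ideal of the simple algebra $\fg(V')$, and it is nonzero for reasons of dimension. So $\fh\supset\fg(V')$.
Since $X$ is exceptional, $a\ge1$, and $a\ge2$ if $n=2$. We take $w=a$.

The eigenvalues of $y$ on $V'\otimes V''$ are symmetric, and zero has multiplicity at most $ah$. Hence $\kappa\ge a(b'-h)/2$, and \eqref{eq:asymp} gives
\[
  \frac{\kappa-m}{ab}\ge\frac{0.99-h/b}{2}-\frac{m}{ab}\ge\frac16-\frac1{200}-\frac1{12}-o(1)\ge\frac1{20}.
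\]
Next, $\fg/\fk_X$ is a quotient of $\fg/\fg(V')\simeq\Hom(V'',V')\oplus\fg(V'')$, which has dimension at most $ab'+a^2=ab$.
Finally, $V'$ is the only irreducible submodule of dimension greater than $b/2$, so $\varphi$ preserves $V'$ and $V''$. Its invariants in each of $\Hom(V'',V')$ and $\End(V'')$ have dimension at most $at$.
\end{proof}

\subsection{Multiplicities of Frobenius eigenvalues}

\begin{lemma}\label{lem:fejer}
Let $X_0$ be a smooth hypersurface of degree $d$ in $\PP^{n+1}$ over $\F_q$. Let $t$ be the largest multiplicity of an eigenvalue of Frobenius on its primitive crystalline cohomology. Then, for every $\ell\ge1$,
\[
  \frac tb\le\frac1{\ell+1}+\frac{2q^{\ell(n+2)/2}}{b}.
\]
\end{lemma}
\begin{proof}
By \cite{De,KM} the eigenvalues are $q^{n/2}\lambda_1,\dots,q^{n/2}\lambda_b$ with $|\lambda_u|=1$ in $\C$. By the trace formula,
\[
  q^{in/2}\Bigl|\sum_u\lambda_u^i\Bigr|=\bigl|\#X_0(\F_{q^i})-\#\PP^n(\F_{q^i})\bigr|\le q^{i(n+1)} .
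\]
Suppose that $\lambda$ occurs $t$ times. Expanding the square gives
\[
  t(\ell+1)^2\le\sum_u\Bigl|\sum_{i=0}^{\ell}(\lambda_u/\lambda)^i\Bigr|^2\le(\ell+1)b+\ell(\ell+1)q^{\ell(n+2)/2}. \qedhere
\]
\end{proof}

\section{From $p$-adic conditions to algebraic ones}\label{sec:algebraic}

This section shows that the conditions of Proposition~\ref{prop:codim} hold only on small subsets of $M$, provided that we stay inside an affinoid. The last subsection finds Galois conjugates that lie in a common affinoid.

\subsection{Ax--Schanuel on an affinoid}

We identify $S_{\C_p}$ with $S_\C$ by means of $\iota$. A closed irreducible subvariety $Y\subset S_\C^{k+1}$ has \emph{small monodromy} if the connected algebraic monodromy group of $\bigoplus_i\pr_i^*V$ on its smooth locus is a proper subgroup of $G^{k+1}$.

We use the following case of the theorem of Bakker and Tsimerman \cite[Theorem 1.1]{BT}.

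\begin{theorem}\label{thm:BT}
Let $\psi$ be the period map to $\cF^{k+1}$ on a simply connected open subset of $S^{k+1}(\C)$. Let $\Theta\subset\cF^{k+1}$ be a closed algebraic subset of codimension greater than $(k+1)m$.
Then each irreducible component of $\psi^{-1}(\Theta)$ lies in a proper weak Mumford--Tate subvariety, and hence in a subvariety with small monodromy.
\end{theorem}

We apply it in two situations. In both, $\delta>0$ is rational.
\begin{enumerate}
\item[(A)] Here $k\ge1$ and $j\in\{0,1\}$, and $T$ is the affinoid of tuples $(s_0,\dots,s_k)$ of points of $S(\cO_{\C_p})$ with $|s_i-s_0^{p^{ij}}|\le p^{-\delta}$ for all $i$. The subset $\Lambda\subset T$ is defined by
\[
  \bigl(\Psi^{ij}_{s_0,s_i}(F_{s_i})\bigr)_{0\le i\le k}\in\Theta_k ,
\]
where $F_s$ is the Hodge filtration of $V_s$ and $\Theta_k$ is formed in $V_{s_0}$.
\item[(B)] Here $k=0$, and we are given $s_*\in S(\cO)$ and a semisimple similitude $\varphi$ of $V_{s_*}$. The affinoid $T$ is defined by $|s-s_*|\le p^{-\delta}$, and $\Lambda\subset T$ is defined by $\Psi^0_{s_*,s}(F_s)\in\Theta_\varphi$.
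\end{enumerate}
By Section~\ref{sec:crys} and the invariance of $\Theta_k$, the set $\Lambda$ is a closed analytic subset of $T$ in both cases.

\begin{lemma}\label{lem:AS}
The set $\Lambda$ is contained in a finite union of subvarieties with small monodromy.
\end{lemma}
\begin{proof}
Affinoid algebras are noetherian, so $\Lambda$ has finitely many irreducible components. Let $\Lambda'$ be one of them, with its reduced structure, and let $x\in\Lambda'(\C_p)$.

On the formal neighbourhood of $x$, trivialize each $\pr_i^*V$ by horizontal sections. The maps $\Psi$ are horizontal, so they become constant similitudes.
The completed ideal $J$ of $\Lambda$ at $x$ is thus generated by the pull-backs of the equations of a fixed closed subset $\Theta\subset\cF^{k+1}$ under the formal period map. By Proposition~\ref{prop:codim}, $\Theta$ has codimension greater than $(k+1)m$.

The formal period map depends only on the algebraic connection and filtration. So $\iota$ identifies it with the Taylor series at $\iota(x)$ of a complex period map $\psi$.
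The germ of $\psi^{-1}(\Theta)$ at $\iota(x)$ has finitely many components. By Theorem~\ref{thm:BT} it lies in a finite union $Y_1\cup\dots\cup Y_r$ of subvarieties with small monodromy.
By the analytic Nullstellensatz, every regular function on $S^{k+1}$ that vanishes on this union has a power in $J$.

The affinoid algebra of $\Lambda'$ is a noetherian domain, so it injects into its completion at $x$. These functions therefore vanish on $\Lambda'$, and $\Lambda'\subset Y_1\cup\dots\cup Y_r$.
\end{proof}

\subsection{Subvarieties with small monodromy}\label{sec:monodromy}

Call $Y\subset S_\C^{k+1}$ \emph{diagonal} if there are $i\ne l$ such that $X_{s_i}\simeq X_{s_l}$ for all $(s_0,\dots,s_k)\in Y$.

\begin{lemma}\label{lem:torelli}
If $Y$ has small monodromy, then $Y$ is diagonal or $\dim\pr_i(Y)<m$ for some $i$.
\end{lemma}
\begin{proof}
Suppose that $Y$ dominates a component of $S_\C$ under each projection. Then the Lie algebra $\mathfrak{m}\subsetneq\fg^{k+1}$ of its monodromy group surjects onto each factor.
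By the Goursat--Ribet lemma, its image in some pair of factors $(i,l)$ is the graph of an isomorphism.
As $b>8$, the standard representation is the only irreducible representation of $\fg$ of dimension $b$. So $\pr_i^*V$ and $\pr_l^*V$ are isomorphic irreducible $\mathfrak{m}$-modules.

On a finite \'etale cover of the smooth locus of $Y$, the flat sections of the rational local system $\Hom(\pr_i^*V,\pr_l^*V)$ then form a line.
By the theorem of the fixed part, this line is a Hodge structure of weight zero, so it has type $(0,0)$.
Hence $X_{s_i}$ and $X_{s_l}$ have isomorphic primitive rational Hodge structures at every smooth point of $Y$.
At a very general point of $Y$ the hypersurface $X_{s_i}$ is very general, so $X_{s_i}\simeq X_{s_l}$ by Donagi's theorem.
The image of $R$ in $S\times S$ is closed, so this holds on all of $Y$.
\end{proof}

\begin{lemma}\label{lem:BKU}
Let $n\ge3$. For each $k\ge0$ there is a proper closed subset $Z_k\subset M_\C$ with the following property. If $Y\subset S_\C^{k+1}$ has small monodromy and is not diagonal, then for some $i$ the image of $\pr_i(Y)$ in $M_\C$ is a point or lies in $Z_k$.
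\end{lemma}
\begin{proof}
We work on one component of $S_\C^{k+1}$. Our variation has level at least three \cite[Corollary 1.6]{BKU}.
By \cite[Theorem 1.5]{BKU}, the strict special subvarieties whose period image has positive dimension in every factor are contained in finitely many of them, say $Y_1,\dots,Y_r$.
The monodromy group of a subvariety is a normal subgroup of the derived group of its generic Mumford--Tate group \cite{An92}. In particular each $Y_u$ has small monodromy.
Let $Z_k$ be the closure of the union of the images in $M_\C$ of those $\pr_i(Y_u)$ that have dimension less than $m$.

Suppose that no $\pr_i(Y)$ is a point. By the infinitesimal Torelli theorem, every factor of the period map is non-constant on $Y$, so the monodromy in every factor is infinite.
If $Y$ were Hodge generic, its connected monodromy group would be normal in $G^{k+1}$, and hence equal to $G^{k+1}$. So $Y$ lies in a strict special subvariety, and therefore in some $Y_u$.
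This $Y_u$ is not diagonal, and Lemma~\ref{lem:torelli} concludes the proof.
\end{proof}

Put $k_{\max}=\max(10^4,\dim\fg)$. For $n\ge3$, take the Zariski closure of the set of algebraic points of $\bigcup_{k\le k_{\max}}Z_k$. It is defined over a number field, and we let $Z$ be the union of its Galois conjugates. This is a proper closed subset of $M$ that does not depend on $p$ or $\iota$.

\begin{definition}
A subset of $M(\Qbar)$ is \emph{sparse} if it is not Zariski dense and, when $n\ge3$, has only finitely many points outside $Z$.
\end{definition}

A finite union of sparse sets is sparse. So is the union of all Galois conjugates of a sparse set, because the Zariski closure of a set of algebraic points is defined over a number field.
Lemmas~\ref{lem:AS}, \ref{lem:torelli} and~\ref{lem:BKU} now give the following.

\begin{corollary}\label{cor:sparse}
In situation \textup{(A)} with $k\le k_{\max}$, or in situation \textup{(B)}, there is a Galois stable sparse set $\Omega$ with the following property. If $(s_0,\dots,s_k)\in\Lambda$ is algebraic over $\Q$ and the $X_{s_i}$ are pairwise non-isomorphic, then some $X_{s_i}$ belongs to $\Omega$. \qed
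\end{corollary}

\subsection{Nearby conjugates in a Lie extension}

\begin{lemma}\label{lem:nearby}
Let $L$ be a Lie extension and let $e,r\ge1$. There are an integer $B$ and a rational $\delta>0$ such that every $s\in\cO^N$ with $[L(s):L]\le e$ satisfies one of the following:
\begin{enumerate}
\item $[\Qur(s):\Qur]\le B$;
\item at least $r$ distinct conjugates $s'$ of $s$ over $\Qur$ satisfy $|s'-s|\le p^{-\delta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $I=\Gal(L/\Qur)$ have dimension $D$. If $D=0$, then (1) holds with $B=e|I|$. So assume $D>0$.
Choose an open normal uniform subgroup $I(1)$, and let $I(i)$ be its subgroup of $p^{i-1}$-th powers. Then $[I(i):I(i+1)]=p^D$.
Sen's theorem \cite{Sen} compares this filtration with the ramification filtration in the upper numbering: there is an integer $c\ge1$ with
\[
  I^{i+c}\subset I(i)\subset I^{i-c}\qquad\text{for all } i\ge1 .
\]
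Fix $j\ge1$ with $p^j\ge r$, and put $\delta_0=p^{-D(j+2c+1)}$.

We first treat a tuple $z$ of integers of $L$, of any length. Let $i$ be minimal such that $I(i)$ fixes $z$. If $i\le j+2c+1$, then the orbit of $z$ has at most $B_0=[I:I(j+2c+1)]$ elements.

Otherwise, some element of $I(i-1)$ moves $z$. Write it as $\gamma^{p^{j-1}}$ with $\gamma\in I(i-j)$. As $\gamma^{p^j}$ fixes $z$, the orbit of $z$ under $\gamma$ has exactly $p^j$ elements.
Put $\Gamma=I/I(i)$ and $u=i-j-c$. The powers of $\gamma$ map into $\Gamma^u$. Normalize the valuation by $v(p)=1$. By the definition of the upper numbering, every $\gamma'\in\Gamma^u$ and every integer $x$ in the fixed field of $I(i)$ satisfy
\[
  v(\gamma'x-x)\ge\int_0^u\frac{d\theta}{|\Gamma^\theta|}\ge\frac1{|\Gamma^{u-1}|}\ge\delta_0 .
\]
The last step uses $I^{u-1}\subset I(i-j-2c-1)$. So $z$ has $p^j$ distinct conjugates within distance $p^{-\delta_0}$.

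Now let $s$ be as in the statement. Let $z$ be the tuple of coefficients of
\[
  P_s(x_0,x)=\prod_{s'}\bigl(x_0-\langle x,s'\rangle\bigr),\qquad x=(x_1,\dots,x_N),
\]
where $s'$ runs over the conjugates of $s$ over $L$. If the orbit of $z$ has at most $B_0$ elements, then (1) holds with $B=eB_0$.
Otherwise there are conjugates $s_1,\dots,s_r$ of $s$ over $\Qur$ such that the $P_{s_l}$ are distinct and congruent to $P_s$ modulo $p^{\delta_0}$.
Substitute $x_0=\langle x,s\rangle$ in $P_{s_l}$. Since the Gauss norm is multiplicative, some conjugate of $s_l$ over $L$ lies within $p^{-\delta_0/e}$ of $s$.
These $r$ points are distinct, because the $P_{s_l}$ are. So (2) holds with $\delta=\delta_0/e$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

We first bound the ramification, then the residue field, and finally treat the finitely many reductions that remain.
Fix $L$ and $e$, an integer $k$ with $1\le k\le k_{\max}$, and an element $\tau\in\Gal(\Qbar_p/\Q_p)$ of degree one.
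Let $E_k$ be the set of $s\in S(\cO)$ that are algebraic over $\Q$ and satisfy
\begin{equation}\label{eq:Ek}
  (k+1)\bigl(\kappa(X_s)-m\bigr)>\nu(\fk_s).
\end{equation}
This set is stable under $\Gal(\Qbar_p/\Q_p)$.

\subsection{The obstruction on a tuple of conjugates}

\begin{proposition}\label{prop:tuple}
Fix $j\in\{0,1\}$ and a rational $\delta>0$. Consider the $s\in E_k$ for which there are $\tau_0=1,\tau_1,\dots,\tau_k$ such that $\tau_i$ has degree $ij$,
\[
  |\tau_is-s^{p^{ij}}|\le p^{-\delta}\qquad\text{for all } i,
\]
and the $X_{\tau_is}$ are pairwise non-isomorphic. The corresponding hypersurfaces $X_s$ form a sparse set.
\end{proposition}
\begin{proof}
The tuple $(\tau_is)_i$ lies in the affinoid of situation (A). Put $F_i=\Psi^{ij}_{s,\tau_is}(F_{\tau_is})$.
The algebra $\fk_{\tau_is}$ splits $F_{\tau_is}$. By Lemma~\ref{lem:transport}, the single algebra $\fk_s$ therefore splits every $F_i$.
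By Lemma~\ref{lem:envelope}, $\kappa(\fk_s,F_i)=\kappa(X_{\tau_is})=\kappa(X_s)$.
So \eqref{eq:Ek} shows that the tuple lies in $\Lambda$. By Corollary~\ref{cor:sparse}, some $X_{\tau_is}$ lies in $\Omega$, and then so does $X_s$.
\end{proof}

\subsection{Bounding the local field}

\begin{proposition}\label{prop:local}
There are an integer $B$ and a sparse set $\Omega$ with the following property. If $s\in E_k$ satisfies $[L(s):L]\le\mu e$ and $X_s\notin\Omega$, then
\begin{equation}\label{eq:local}
  [\Qur(s):\Qur]\le B\qquad\text{and}\qquad X_s\simeq X_{\tau^js}\ \text{ for some } 1\le j\le k .
\end{equation}
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:nearby} with $\mu e$ in place of $e$ and with $r=\mu(k+1)$.
If its second alternative holds, then $k+1$ of the nearby conjugates of $s$ give pairwise non-isomorphic hypersurfaces. These conjugates are within $p^{-\delta}$ of each other and differ by elements of degree zero.
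By Proposition~\ref{prop:tuple} with $j=0$, this confines a conjugate of $X_s$ to a sparse set, and hence $X_s$ as well.

We may therefore assume that $[\Qur(s):\Qur]\le B$. Let $[\bar s]$ be the tuple of Teichm\"uller lifts of the coordinates of $\bar s$.
Then $|s-[\bar s]|\le p^{-1/B}$ and $\tau^i[\bar s]=[\bar s]^{p^i}$. Hence $|\tau^is-s^{p^i}|\le p^{-1/B}$ for all $i\ge0$.
Apply Proposition~\ref{prop:tuple} with $j=1$ and $\tau_i=\tau^i$. Outside a sparse set we obtain $X_{\tau^is}\simeq X_{\tau^ls}$ for some $0\le i<l\le k$. Conjugating by $\tau^{-i}$ gives \eqref{eq:local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:allp}]
Take $k=\dim\fg$. Then \eqref{eq:Ek} holds for every atypical hypersurface.
By Section~\ref{sec:moduli} and Proposition~\ref{prop:local}, every atypical $X\in\Sigma(L,e)$ outside a sparse set is of the form $X_s$ with $s$ satisfying \eqref{eq:local}.
The field $\Q_p(X)\subset\Q_p(s)$ has ramification index at most $B$. It is fixed by $\tau^j$, so its residue degree divides $j$. We may take $f=kB$.
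\end{proof}

\subsection{The remaining reductions}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $d_1(n)$ as in Proposition~\ref{prop:gap}, and large enough that $b\ge d^{n+1}/2$. By the remarks preceding that proposition, it suffices to show that the exceptional hypersurfaces in $\Sigma(L,e)$ form a sparse set.

Take $k=10^4$. Parts (1) and (2) of Proposition~\ref{prop:gap} show that \eqref{eq:Ek} holds for every exceptional hypersurface.
By Proposition~\ref{prop:local}, we need only consider the exceptional $X_s$ for which $s$ satisfies \eqref{eq:local}, with $j$ fixed. Put $q=p^j$.

\emph{There are finitely many reductions.}
Choose an isomorphism $g\colon X_s\to X_{\tau^js}$. It extends over $\cO$, since $R$ is finite over $S\times S$.
Its reduction $\bar g$ is an $\overline\F_p$-point of the closed subscheme of $R_{\F_p}$ defined by $\pr_2=\Fr^j\circ\pr_1$.
The map $\pr_2$ is \'etale and $\Fr^j$ has zero differential. So the tangent spaces of this subscheme vanish, and it is finite. We may therefore fix $\bar s$ and $\bar g$.

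\emph{Frobenius has small eigenspaces.}
Let $\pi\colon X_{\bar s}\to X_{\bar s}$ be the relative $q$-Frobenius followed by $\bar g^{-1}$. By Lang's theorem for $\mathrm{PGL}_{n+2}$, the map $\pi$ is the Frobenius endomorphism of a smooth hypersurface over $\F_q$.
Let $\varphi$ be the semisimple part of $\pi^*$ on the primitive crystalline cohomology, and let $t$ be the largest dimension of an eigenspace of $\varphi$.
Apply Lemma~\ref{lem:fejer} with $\ell=10^5$. Since $q^\ell\le p^{10^9}\le d$, we get
\begin{equation}\label{eq:t}
  \frac tb<10^{-5}+4d^{-n/2}<2\cdot10^{-5}.
\end{equation}

\emph{The Hodge filtration is obstructed.}
As an operator on $V_s$ we have $\pi^*=\Psi^j_{s,\tau^js}\circ(g^{-1})^*$.
The map $(g^{-1})^*$ conjugates $\fh_s$ to $\fh_{\tau^js}$, and Lemma~\ref{lem:transport} shows that the second map conjugates it back.
So $\pi^*$ normalizes $\fh_s$. Hence $\varphi$ normalizes $\fh_s$ and $\fk_s$. Proposition~\ref{prop:gap} and \eqref{eq:t} give
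\[
  \dim(\fg/\fk_s)^\varphi\le2wt<10^{-4}wb\le\kappa(X_s)-m .
\]

Fix a lift $s_*$ of $\bar s$ to the integers of $\Qur$. Then $|s-s_*|\le p^{-1/B}$.
The map $\Psi^0_{s_*,s}$ identifies $\varphi$ with a similitude of $V_{s_*}$ that depends only on $\bar s$ and $\bar g$.
The inequality above says that $\Psi^0_{s_*,s}(F_s)\in\Theta_\varphi$. Thus $s$ lies in the set $\Lambda$ of situation (B), with $\delta=1/B$, and Corollary~\ref{cor:sparse} completes the proof.
\end{proof}

\section{Examples}\label{sec:examples}

The first two examples describe sets to which Theorem~\ref{thm:main} applies. The third shows where the method stops.

\begin{example}\label{ex:density}
As $d\to\infty$, the proportion of forms of degree $d$ over $\F_p$ that define a smooth hypersurface in $\PP^{n+1}$ tends to $\prod_{i=1}^{n+2}(1-p^{-i})$ \cite{Po}. This product tends to one with $p$.
Fix $n$ and $\varepsilon>0$. For all large $d$, there is therefore a set of integral forms of density greater than $1-\varepsilon$, defined by congruences modulo one prime, in which the exceptional hypersurfaces are not Zariski dense.
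For $n\ge3$, they give only finitely many points of $M\setminus Z$.
\end{example}

\begin{example}\label{ex:fermat}
Let $n\ge4$ be even, and let $d=2^a+1$ with $a$ large. Consider the hypersurfaces
\[
  x_0^d+\dots+x_{n+1}^d+2g(x_0,\dots,x_{n+1})=0,
\]
where $g$ runs over all forms of degree $d$ whose coefficients are cyclotomic integers. They are Zariski dense in $M$, and their fields of definition have unbounded ramification at $2$.
They all reduce to the Fermat hypersurface in characteristic two, which is supersingular \cite{SK}. Counting the Tate classes of this reduction therefore gives no bound on their algebraic classes.
Theorem~\ref{thm:main}, with $p=2$ and $L=\Q_2^{\mathrm{ab}}$, shows that all but finitely many of those outside $Z$ have middle Picard number one.
\end{example}

\begin{example}\label{ex:hermitian}
Let $d=p+1$. The Frobenius of the Fermat hypersurface over $\F_{p^2}$ acts on the primitive cohomology as a scalar, so it normalizes every subalgebra of $\fg$.
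For a lift to $W(\F_{p^2})$, the last step of the proof of Theorem~\ref{thm:main} then gives no information. Theorem~\ref{thm:allp} still applies, but it does not cover these lifts, whose local degree is at most two.
\end{example}

\end{document}
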